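# Games for fat minors and asymptotic dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every finite graph $F$ and every $K$, the locally finite graphs with no $K$-fat $F$ minor have asymptotic dimension, and even Assouad–Nagata dimension, at most $15$. This answers a question of Bonamy, Bousquet, Esperet, Groenland, Liu, Pirot and Scott, who asked for a bound independent of $F$ and $K$. The same bound follows for every class that excludes an induced minor.

The proof colours a graph along a monotone strategy in a captain and robber game. Each barrier of the strategy is essentially one-dimensional, except where many earlier barriers run side by side. There we start a new game. A three-page book embedding shows that only three nested games are needed, whichever graph is excluded.

## 1 Introduction

Asymptotic dimension goes back to Gromov [12]. A class of graphs has *asymptotic dimension* at most $n$ if there is a function $f$ with the following property. For every integer $s\ge1$, every graph in the class has a vertex colouring with $n+1$ colours in which each monochromatic sequence with consecutive distances at most $s$ has diameter at most $f(s)$. If $f$ can be chosen linear, the class has *Assouad–Nagata dimension* at most $n$.

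Bonamy et al. [9] proved that every class excluding a minor has asymptotic dimension at most $2$. Dimension is a metric notion, so it is natural to exclude minors only at large scale. A *$K$-fat model* of a graph $F$ in $G$ consists of a connected *branch set* $A_a\subseteq V(G)$ for each vertex $a$ of $F$, and a connected *link* $L_{ab}$ meeting $A_a$ and $A_b$ for each edge $ab$. Any two of these sets must be at distance at least $K$, unless they are a link and one of its two branch sets. If such a model exists, $F$ is a *$K$-fat minor* of $G$. Bonamy et al. asked the following (see also [13]).

*Is there a constant $d$ such that, for all $F$ and $K$, the graphs with no $K$-fat $F$ minor have asymptotic dimension at most $d$?*

The bound $1$ is known when $F$ is $K_4$ [4] or a tree [15]. Hickingbotham [13] obtained the bound $2$ for hereditary classes of bounded degree. The closest earlier work is by Hickingbotham, Illingworth, Micek and Walczak [14]. They prove that the dimension is bounded when a planar graph is excluded as a fat minor, or a string graph as an induced minor. For general $F$ they list even boundedness as open, for both kinds of minor. The question cannot be reduced to ordinary minors by a quasi-isometry [3].

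We give a positive answer.

**Theorem 1.1.** *For every finite graph $F$ and every $K$, the class of locally finite graphs with no $K$-fat $F$ minor has Assouad–Nagata dimension at most $15$.*

We use a game that resembles Adler's captain and robber game [2] and borrows its terminology. Her idea is to treat barriers abstractly, to turn the absence of an obstruction into a *monotone* strategy for the captain, and to read a decomposition off the strategy tree. Our game has fat clique models as obstructions. Her duality theorem assumes weak submodularity, which we do not have for barriers made of balls, so we construct the strategy directly.

Several other ingredients have precedents. Playing against a growing clique model, with shortest paths as barriers, comes from [6, 5, 1]. Lemma 4.1 is a form of the finite union theorem [7]. The reduction to $3$-fat minors is from [10]. The routing in the appendix is related to the grids with jumps used in [13].

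Here is the reason why the bound does not depend on $F$. The neighbourhood of a shortest path can be coloured with two colours. However, the captain's paths are shortest only inside the robber space, and their neighbourhoods may leak through older barriers. If we trace a leak backwards, we either reach a path that accounts for it, or we find many distant connected sets nearby. In the second case these sets form a wall. We put the wall aside and play a new game on the leaking vertices, in a region that avoids it. Three walls attached to many distant vertices contain a fat model of $F$, so the recursion has depth three. Each game doubles the number of colours.

Sect. 2 introduces walls and arenas and states the theorem that we prove by induction. Sect. 3 constructs the captain's strategy. Sect. 4 treats the leaking vertices, and Sect. 5 completes the induction. Sect. 6 derives Theorem 1.1 and its consequences, and Sect. 7 lists open questions. Three combinatorial lemmas are proved in the appendix.

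## 2 Walls and Arenas

A vertex set is *connected* if it is nonempty and induces a connected subgraph. We write $N_r(S)$ for the set of vertices at distance at most $r$ from $S$. Two sets are *apart* if their distance is at least $5$.

**Fact 2.1** (Atneosen; see [8]). *Every finite graph has a subdivision whose vertices can be linearly ordered, and whose edges can be split into three classes, so that no class contains edges $ab$ and $a'b'$ with $a<a'<b<b'$.*

**Proviso 2.2.** Until Sect. 6, $t\ge5$ is fixed and $G$ is a locally finite graph with no $3$-fat $K_t$ minor. We fix a subdivision $F_0$ of $K_t$ as in Fact 2.1 and put $m_0:=5|E(F_0)|+1$.

**Definition 2.3.** A *wall* with finite index set $U$, *height* $m$ and *gap* $g$ consists of finite connected *bands* $B_1,\dots,B_m$ and finite connected *pieces* $T_u^0,\dots,T_u^m$ for $u\in U$. Writing $B_0:=\bigcup_uT_u^0$, we require:

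- **(W1)** $T_u^j\subseteq B_j$, and consecutive pieces with the same index $u$ intersect;
- **(W2)** $B_i$ and $B_j$ are at distance greater than $g$ whenever $|i-j|\ge2$.

The *column* of $u$ is $T_u:=\bigcup_jT_u^j$. For an interval $I$ we write $T_u[I]$ and $B[I]$ for the corresponding unions.

The next lemma lets us cut a wall so that columns which are close at the cut become attached to one common connected set. It is proved in the appendix.

**Lemma 2.4.** *There are $m$ and $\kappa$, depending only on $t$, with the following property. Consider a wall of height $m$ and gap $g\ge100$ in a locally finite graph with no $5$-fat $K_t$ minor. Let $\delta$ be a pseudometric on $U$ such that $d(T_u,T_v)\le g$ implies $\delta(u,v)\le1$.*

*Then there are an interval $I=[i-5,i+m_0+4]\subseteq[2,m]$, a partition of $U$ into at most $\kappa$ classes, and connected sets $\Theta_u$ with*
$$T_u[i-2,i+2]\subseteq\Theta_u\subseteq N_{10}(B[i-2,i+2]),$$
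*such that for $u,v$ in the same class*
$$d\big(\Theta_u\cup T_u[I],\ \Theta_v\cup T_v[I]\big)\le g/10\quad\Longrightarrow\quad\Theta_u=\Theta_v\ \text{ and }\ \delta(u,v)\le12. \tag{1}$$

**Definition 2.5.** A *$\Delta$-arena with $p$ pages* consists of a finite family $(X_u)_{u\in U}$ of finite connected sets of $G$, the *cells*, and $p$ walls in $G$, the *pages*. Each page has index set $U$, height $m_0$ and gap $\Delta$. Its pieces $T_u^0$ are called *stems*. The *ground* is $Y:=\bigcup_uX_u$. Each page must satisfy:

- **(A1)** The stem $T_u^0$ meets $X_u$. The bands $B_1,\dots,B_{m_0}$ are at distance greater than $\Delta$ from $Y$. The whole page is at distance greater than $\Delta$ from every other page.
- **(A2)** If $d_G(T_u,T_v)\le\Delta$, then $X_u\cap X_v\neq\emptyset$.
- **(A3)** A cell within distance $\Delta$ of a stem contains every ground vertex within distance $\Delta$ of that stem.

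Cells may overlap and may have large diameter. The *shortcut graph* $H$ of the arena is obtained from $G$ by turning every cell into a clique. The *lift* $S^\uparrow$ of a set $S$ is the union of $S$ and all cells meeting it.

If $S$ is connected in $H$, then $S^\uparrow$ is connected in $G$. Moreover $d_G(S_1^\uparrow,S_2^\uparrow)\ge d_H(S_1,S_2)-2$. Hence $H$ has no $5$-fat $K_t$ minor.

A *hop* joins two ground vertices that lie in a common cell or are at distance at most $\Delta$ in $G$.

**Theorem 2.6.** *For $p\in\{0,1,2,3\}$ there are $\Delta_p\ge20$ and $h_p$, depending only on $t$, with the following property. The ground $Y$ of every $\Delta_p$-arena with $p$ pages can be coloured with $2^{4-p}$ colours so that any two vertices of a monochromatic connected set of $H[Y]$ are joined by at most $h_p$ hops.*

We use downward induction on $p$. The induction starts with the following lemma, whose proof is in the appendix.

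**Lemma 2.7.** *There is $N$, depending only on $t$, such that no $20$-arena with three pages has $N$ cells at pairwise distance greater than $20$ in $G$.*

On a shortest sequence of hops, choose every fourth vertex and a cell containing it. These cells are at pairwise distance greater than $\Delta$. So Theorem 2.6 holds for $p=3$ with $\Delta_3=20$ and $h_3=4N$, for any colouring.

## 3 A Monotone Strategy for the Captain

**Proviso 3.1.** In Sects. 3–5 we fix $p\le2$ and assume Theorem 2.6 for $p+1$. We put
$$\Delta':=\Delta_{p+1},\qquad c:=2^{3-p},\qquad g:=10(\Delta'+2).$$
We fix a $\Delta$-arena with $p$ pages, where $\Delta=10\Lambda$ and $\Lambda$ is chosen in Sect. 5. Distances $d$, neighbourhoods, paths and connectedness refer to its shortcut graph $H$, unless $G$ is mentioned.

Let $\Phi$ be the union of the pages, with $d_G(x,\emptyset)=\infty$. The game is played on the finite set
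$$\Omega:=Y\cup\big\{x \mid d_G(x,Y)\le\min\{\Lambda,\ d_G(x,\Phi)-\Lambda\}\big\}.$$
In $G$, the set $\Omega\setminus Y$ is at distance at least $\Lambda$ from $\Phi$, and $\Omega$ is at distance at least $\Lambda$ from all bands of the pages.

**Lemma 3.2.** *If $y\in Y$, $x\in\Omega$ and $d(y,x)\le\Lambda$, then some shortest $y$–$x$ path lies in $\Omega$.*

*Proof.* Every shortest path of $G$ from $x$ to $Y$ lies in $\Omega$. Indeed, each step decreases $d_G(\cdot,Y)$ by one and $d_G(\cdot,\Phi)$ by at most one.

Let $P$ be a shortest $y$–$x$ path, and suppose it contains a vertex $z\notin\Omega$. Let $y'$ be the last ground vertex before $z$. From $y'$ to the next ground vertex, or to $x$ if there is none, $P$ uses only edges of $G$. So $d_G(z,Y)\le\Lambda$, and hence $d_G(z,\Phi)<2\Lambda$. By (A1), $y'$ is within $G$-distance $3\Lambda$ of a stem. By (A3), every ground vertex within $G$-distance $2\Lambda$ of $y'$ shares a cell with $y'$.

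Since $P$ is shortest, it has no ground vertex after $z$. This holds for every such $z$, so $P$ lies in $\Omega$ up to $y'$. By the first paragraph, some ground vertex is closer to $x$ in $G$ than $y'$ is. Let $y''$ be a closest one. Replace the end of $P$ by the edge $y'y''$ and a shortest $y''$–$x$ path of $G$. The result lies in $\Omega$ and is no longer than $P$. ∎

For $D\subseteq\Omega$, let $\partial D$ be the set of vertices of $\Omega\setminus D$ with a neighbour in $D$. A set $R$ is *$r$-anchored* if each of its vertices is joined to $R\cap\Omega$ by a path in $R$ of length at most $r$.

**The strategy.** Let $K_1,\dots,K_t$ be integers with $K_t=10g$ and $K_{i-1}\ge10K_i$. A *position* consists of:

- a connected *robber space* $D\subseteq\Omega$;
- a model of a complete graph, with branch sets $A_1,\dots,A_j$ and links $L_{ab}$ for $a<b\le j$;
- *barriers* $\Pi_1,\dots,\Pi_j$;
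- robber spaces $E_1\supseteq\dots\supseteq E_j\supseteq E_{j+1}=D$ from the play so far.

Initially $j=0$ and $D$ is a component of $H[\Omega]$.

An *$i$-candidate* is a path of length $K_i+1$ from a vertex of $D$ to $A_i$. For $i=1,\dots,j$ in turn, the captain tries to choose an $i$-candidate $L_i$ that is apart from $A_{i+1},\dots,A_j$, from all links, and from $L_1,\dots,L_{i-1}$. She then makes one of two moves.

- *Extension, of rank $j+1$.* Suppose all choices succeed. She picks a vertex of $D$ and joins it to the start of each $L_i$ by a shortest path of $H[D]$. The union of these paths is $A_{j+1}$, and $L_{i,j+1}:=L_i$. If $j=0$, then $A_1$ is a one-vertex path.
- *Merge, of rank $i$.* Suppose the choice first fails at $i$. She replaces $A_i$ by the union of $A_i,\dots,A_j$, the links $L_{il}$ with $l>i$, and all $i$-candidates. Everything with an index greater than $i$ is discarded.

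After a move of rank $i$ she builds the barrier $\Pi_i:=D\cap N_{K_i}(A_i)$. The robber chooses a component of $H[D\setminus\Pi_i]$, which becomes the new robber space $E_{i+1}$.

The moves that built the barriers of a position are its *current* moves. Along a play, the robber space only shrinks and the union of the branch sets only grows.

**Lemma 3.3.** *Every play is finite, and every position satisfies:*

- **(S1)** *The model is $5$-fat. In particular $j<t$.*
- **(S2)** *$A_i$ is $(K_i+1)$-anchored, $A_i\subseteq N_{K_i+1}(E_i)$ and $d(A_i,E_{i+1})>K_i$. Also $d(L_{ab},E_{b+1})\ge K_b/2$.*
- **(S3)** *$\partial E_{i+1}\subseteq\Pi_1\cup\dots\cup\Pi_i$ for $0\le i\le j$.*

*Moreover, if the captain makes a merge of rank $i$ from this position, then:*

- **(S4)** *Each vertex of the new barrier is within distance $4K_i$ of $\Omega\setminus D$. It is also within distance $3K_i$ of some $A_l$ with $l>i$, of a link, or of one of $L_1,\dots,L_{i-1}$.*

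*Proof.* We use induction along the play. The statements on $A_i$ in (S2) are immediate from the rules.

Consider a new link $L_{ab}$ and its vertex at $r$ steps from the start. This vertex is at distance at least $r$ from $D$, because $d(A_a,D)>K_a$. It is at distance greater than $K_b-r$ from the next robber space, because the link starts in $A_b$. This proves (S2).

For (S1), a new or enlarged branch set $A_i$ lies in $N_{K_i+1}(E_i)$. By (S2) it is apart from $A_a$ for $a<i$ and from $L_{ab}$ for $b<i$. Likewise a new link $L_i\subseteq N_{K_i+1}(D)$ is apart from $A_a$ for $a<i$. The remaining conditions hold by the choice of the $L_i$.

In a merge of rank $i$, a vertex of $D$ with a neighbour in $\Pi_i$ starts an $i$-candidate. A vertex of $D$ with a neighbour in $\Pi_l$, where $l>i$, is within distance $K_l+1$ of $A_l$. So all these vertices enter the new barrier. This gives (S3) for merges, and it is clear for extensions. If $j\ge1$, some vertex of $D$ has a neighbour in $\Pi_j$. Hence every new barrier is nonempty, and plays are finite.

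For (S4), a vertex of the new barrier is not within distance $K_i$ of the old $A_i$. So it is within distance $K_i$ of some $A_l$ with $l>i$, of a link, or of an $i$-candidate. Every $i$-candidate comes within distance $4$ of one of the sets listed in (S4), since the choice failed. This proves the second assertion. The first holds because the vertex is within distance $2K_i+1$ of one of the old sets $A_i,\dots,A_j$, and these are $(K_i+1)$-anchored and disjoint from $D$. ∎

By (S2), the branch sets of a position are at distance greater than $2g$ from each other and from $D$.

## 4 Fenced Sets

Let $W\subseteq Y$, and let $\delta$ be a pseudometric on $W$. A *$(\delta,s)$-sequence* is a sequence of vertices in which consecutive terms are joined by a path of $H[W]$ of $\delta$-diameter at most $s$. We bound the diameter of these paths, not their length. This is what makes the next lemma work.

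**Lemma 4.1.** *Let $\delta\ge\delta'$ be pseudometrics on $W$, and let $Z_1,Z_2\subseteq W$ be disjoint coloured sets. Suppose that:*

- *monochromatic $(\delta,s)$-sequences in $Z_1$ have $\delta'$-diameter at most $\beta$;*
- *monochromatic $(\delta',\beta+2s)$-sequences in $Z_2$ have $\delta'$-diameter at most $\beta'$.*

*Then monochromatic $(\delta,s)$-sequences in $Z_1\cup Z_2$ have $\delta'$-diameter at most $\beta'+2\beta+2s$.*

*Proof.* Take such a sequence. Between two successive terms in $Z_2$, the joining paths have a connected union of $\delta'$-diameter at most $\beta+2s$. So the terms in $Z_2$ form a $(\delta',\beta+2s)$-sequence. If there are such terms, every other term is within $\delta'$-distance $\beta+s$ of one of them. ∎

Call $Z\subseteq W$ *thin in $(W,\delta)$* if, for every $s$, it has a $c$-colouring whose monochromatic $(\delta,s)$-sequences have bounded $\delta$-diameter. Here and below, *bounded* means bounded in terms of $t$ and the numerical parameters in use, such as $s$, independently of $G$ and the arena. By Lemma 4.1, a union of boundedly many thin sets is thin.

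We also need an elementary lemma, proved in the appendix.

**Lemma 4.2.** *For all positive integers $q',g,m$ and all sufficiently large $n$ the following holds. Among any $n$ disjoint nonempty subsets of $\{0,\dots,q'n\}$ there are $S_1,\dots,S_{m+1}$, with minima $f_1<\dots<f_{m+1}$, such that $f_{j+1}-f_j>2g$ and $S_j\cap[f_{j+1},f_{m+1}]=\emptyset$ for all $j\le m$.*

The following lemma is the only place where the induction hypothesis is used.

**Lemma 4.3.** *For every positive integer $q$ there is $k=k(q)\ge g$ such that the following holds with $\rho:=qk$, provided $\Lambda\ge3\rho$.*

*Let $W\subseteq Y$, and let $\delta$ be a pseudometric on $W$ such that $d(x,y)\le3\rho$ implies $\delta(x,y)\le1$. Let $\mathcal R$ be a family of at most $M$ finite, connected, $\rho$-anchored sets, each at distance greater than $g$ from $W$.*

*Call $x\in W$ fenced if there are $k$ sets $R\in\mathcal R$, at pairwise distance greater than $2g$, with $d(x,R\cap\Omega)\le\rho$. Then the set of fenced vertices is thin in $(W,\delta)$.*

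*Proof.* Let $m$ be as in Lemma 2.4. Choose $k\ge g$ so that Lemma 4.2 applies with $q'=2tq$ and $n=\lceil k/(2t)\rceil$.

*Step 1: Fixing the distances.* Let $C_s(x)$ be the union of all paths of $H[W]$ that start at $x$ and have $\delta$-diameter at most $s$. The *$s$-type* of $x$ is the vector
$$\big(\min\{\rho+1,\ d(C_s(x),R\cap\Omega)\}\big)_{R\in\mathcal R}.$$
No coordinate increases when $s$ grows.

*Claim.* Every set $Z$ of fenced vertices with a common $s$-type has a $c$-colouring whose monochromatic $(\delta,s)$-sequences have bounded $\delta$-diameter.

The claim implies the lemma. List the boundedly many possible types in decreasing lexicographic order as $\tau_1,\tau_2,\dots$. At stage $a$, apply the claim to the uncoloured fenced vertices of $s_a$-type $\tau_a$. Here $s_1=s$, and $s_a\ge s_{a-1}$ is large enough for Lemma 4.1 to combine this colouring with the earlier ones. After stage $a$, every uncoloured fenced vertex has $s_a$-type below $\tau_a$. So all fenced vertices are eventually coloured.

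To prove the claim, put $W':=\bigcup_{x\in Z}C_s(x)$. The joining paths of a $(\delta,s)$-sequence in $Z$ lie in $W'$. It therefore suffices to show that $Z$ is thin in $(W',\delta)$, with bounds that may depend on $s$. In particular, we may split $Z$ into boundedly many classes and treat each separately.

*Step 2: Finding a wall.* Let $R_1,\dots,R_k$ witness that some vertex of $Z$ is fenced. For $x\in Z$ and $a\le k$, let $\gamma_x^a$ be a shortest path from $C_s(x)$ to $R_a\cap\Omega$. Its length is at most $\rho$ and does not depend on $x$. By Lemma 3.2 we choose it inside $\Omega$. Write $\gamma^a_x(h)$ for its vertex at $h$ steps from the start. Comparing distances to $R_a\cap\Omega$ gives
$$d(\gamma_x^a(h),W')\ge h,\qquad d(\gamma_x^a(h),\gamma_y^a(h'))\ge|h-h'|. \tag{2}$$
After splitting $Z$, we may assume that the sets
$$S_{ab}:=\{h\mid d(\gamma_x^a(h),R_b)\le g\}$$
do not depend on $x$. For fixed $a$ they are pairwise disjoint.

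Suppose there are $t$ indices such that $S_{ab}=\emptyset$ for all distinct $a,b$ among them. Then $Z$ has no $\binom t2$ vertices at pairwise $\delta$-distance greater than $2s+1$. Otherwise the $t$ sets $R_a$, with links $\gamma_x^a\cup C_s(x)\cup\gamma_x^b$ using a different $x$ for each pair, would form a $5$-fat model of $K_t$. So $Z$ is covered by boundedly many sets of bounded $\delta$-diameter, and is thin.

Now suppose there are no such indices. A digraph of maximum out-degree $r$ has a proper $(2r+1)$-colouring. Hence, for some $a$, at least $k/(2t)$ of the sets $S_{ab}$ are nonempty, counting $S_{aa}$. Put $\gamma_x:=\gamma_x^a$. Apply Lemma 4.2 to these sets, and renumber so that $S_j$ belongs to $R_j$.

With $f_0:=0$, let $T_x^j$ be the subpath of $\gamma_x$ between positions $f_j$ and $f_{j+1}$. For $1\le j\le m$, let $B_j$ consist of $R_j$, all pieces $T_x^j$, and a path of length at most $g$ from each $\gamma_x(f_j)$ to $R_j$.

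By (2) and Lemma 4.2, this is a wall in $H$ of height $m$ and gap $g$. Its columns lie in $\Omega$, its bands are $\rho$-anchored, and
$$d(B_j,W')>g\quad\text{for }j\ge2. \tag{3}$$
If $d(T_x,T_y)\le g$, then $\delta(x,y)\le2s+1$. Apply Lemma 2.4 with the pseudometric $\delta/(2s+1)$ to obtain $i$, $I$ and the sets $\Theta_x$. After splitting again, we may assume that $Z$ is one of its classes.

*Step 3: A new arena.* Let $s'\ge s$, and define $C'(x)$ like $C_{s'}(x)$, but inside $W'$. For $x\in Z$ we take the new cell
$$X'_x:=\big(C'(x)\cup T_x[0,i]\cup\Theta_x\big)^\uparrow.$$
Choose an old index $u(x)$ with $x\in X_{u(x)}$. Then $X_{u(x)}\subseteq X'_x$. We keep the old pages, giving $x$ the columns of $u(x)$ and forgetting all other stems. We add a new page with stems $T_x[i+3,i+4]^\uparrow$, bands $B_{i+5}^\uparrow,\dots,B_{i+m_0+4}^\uparrow$, and the corresponding lifted pieces.

We check that this is a $\Delta'$-arena with $p+1$ pages. If two lifts are within distance $\Delta'$ in $G$, the original sets are within distance $g/10$ in $H$.

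First consider the new page. By (W2) and (3), it has gap $\Delta'$, and its bands are at $G$-distance greater than $\Delta'$ from the new ground. Its stems meet their cells, and (A2) follows from (1). Suppose a vertex of $X'_y$ is within $G$-distance $\Delta'$ of the new stem of $x$. By (W2) and (3) it lies in $\Theta_y^\uparrow$, and $\Theta_y=\Theta_x$ by (1). This proves (A3).

Next consider the old pages. They still satisfy (A2). From every vertex of a new cell or of the new page, a path of length at most $\rho+11$ leads to $\Omega$. Until it first meets $\Omega$, it uses only edges of $G$. Since $\Lambda>\Delta'+\rho+11$, all these vertices are at $G$-distance greater than $\Delta'$ from the old bands.

Let $S$ be an old stem of some $x\in Z$. We claim that
$$d_G\big(S,\ N_{11}(B_j)\big)>\Delta'\quad\text{for }j\ge2. \tag{4}$$
Otherwise, start at a vertex of $N_{11}(B_j)$ close to $S$. Walk at most $11$ steps to $B_j$, and then at most $\rho$ steps inside $B_j$ to $\Omega$. The first vertex of $\Omega$ on this walk is at $G$-distance less than $\Lambda$ from $S$. So it lies in $Y$, and hence in $X_{u(x)}$ by (A3). Thus $d(x,B_j)\le12$, contradicting (3).

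By (4), the new page is at $G$-distance greater than $\Delta'$ from $S$, which completes (A1). Finally, let $z\in X'_y$ be within $G$-distance $\Delta'$ of $S$. By (4), $z$ lies in $(C'(y)\cup T_y[0,i])^\uparrow\subseteq\Omega$. So $z\in Y$, and $X'_y$ includes an old cell containing $z$. That cell contains every vertex of $Y$ within $G$-distance $\Delta$ of $S$. This proves (A3) for the old pages.

*Step 4: Colouring.* Suppose $d_G(X'_x,X'_y)\le\Delta'$. If this is witnessed by a vertex of $\Theta_x^\uparrow$ or $\Theta_y^\uparrow$, then (W2), (3) and (1) give $\delta(x,y)\le12(2s+1)$. Otherwise $d(C'(x),C'(y))\le3\rho$, so $\delta(x,y)\le2s'+1$. Hence vertices of $Z$ joined by boundedly many hops of the new arena are at bounded $\delta$-distance.

Colour the new ground with $c$ colours, using Theorem 2.6 for $p+1$. Consecutive terms of a $(\delta,s')$-sequence in $Z$, taken in $W'$, lie in a common new cell. So a monochromatic sequence is connected in the new shortcut graph, and therefore has bounded $\delta$-diameter. ∎

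## 5 Colouring the Strategy Tree

We now fix the constants. Starting from $K_t=10g$, define for $i=t,\dots,1$
$$q_i:=10tK_i,\qquad k_i:=k(q_i),\qquad\rho_i:=q_ik_i,\qquad K_{i-1}:=10\rho_i.$$
Put $\Lambda:=K_0$ and $\Delta_p:=10\Lambda$. For a connected set $E$, let $\delta_E$ be the distance in $H[E]$.

Follow the strategy against all choices of the robber. Let $\mu$ be a move of rank $i$, made from the robber space $D(\mu)$, and let $\Pi(\mu)$ be its barrier. Let $W(\mu)$ be the set of ground vertices of $D(\mu)$ not coloured by earlier moves. The move $\mu$ colours the set
$$Z(\mu):=W(\mu)\cap N_{K_i/2}(\Pi(\mu)).$$
Since plays are finite, the sets $Z(\mu)$ partition $Y$. We write $E(\mu)$ for the space $E_i$ of the position in which $\mu$ is made.

**Lemma 5.1.** *For every $s$, the set $Z(\mu)$ has a $c$-colouring whose monochromatic $(\delta_{D(\mu)},s)$-sequences, taken in $W(\mu)$, have bounded $\delta_{E(\mu)}$-diameter.*

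*Proof.* Let $i$ be the rank of $\mu$, and write $W,E,\rho,k$ for $W(\mu),E(\mu),\rho_i,k_i$.

The vertices of $W$ were left uncoloured by the moves that built $\Pi_1,\dots,\Pi_{i-1}$. So they are at distance greater than $5\rho$ from these barriers, and by (S3) from $\partial E$. By Lemma 3.2,
$$\delta_E(x,y)=d(x,y)\quad\text{for all }x,y\in W\text{ with }d(x,y)\le3\rho. \tag{5}$$

For $x\in Z(\mu)$ we trace moves $\mu_0=\mu,\mu_1,\mu_2,\dots$ backwards along the play. They will have rank at least $i$, will be made while the same barriers $\Pi_1,\dots,\Pi_{i-1}$ stand, and will satisfy
$$d(x,\Pi(\mu_e))\le4K_i(e+1).$$
We perform the following step for $e=0,\dots,tk$. All distances that arise are at most $4K_i(tk+3)\le\rho$.

- *If $\mu_e$ is an extension*, let $R_e$ be its new branch set. One of the paths $P$ forming $R_e$ is within distance $4K_i(e+2)$ of $x$. By Lemma 3.2, a path of at most this length joins $x$ to $P$ inside $\Omega$. If it stays in $D(\mu_e)$, we stop and assign $x$ to $P$. Otherwise it meets $\partial D(\mu_e)$.
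- *If $\mu_e$ is a merge*, we use (S4). If $x$ is within distance $\rho$ of a vertex of one of the links or paths listed there, we stop and assign $x$ to that vertex. Otherwise (S4) gives a branch set $R_e$ within distance $4K_i(e+2)$ of $x$, whose index exceeds the rank of $\mu_e$. By (S4) and Lemma 3.2, $x$ is also within distance $4K_i(e+2)$ of $\partial D(\mu_e)$.

If we have not stopped, (S3) shows that $x$ is within distance $4K_i(e+2)$ of a barrier of the position before $\mu_e$. This barrier is not one of $\Pi_1,\dots,\Pi_{i-1}$. Let $\mu_{e+1}$ be the move that built it.

Each step has fewer than $t$ choices for $\mu_{e+1}$. So, over all $x$, only boundedly many moves, paths, assigned vertices and sets $R_e$ occur. Let $\mathcal R$ consist of the sets $R_e$ with $e\ge1$. By (S2) they are $\rho$-anchored. They lie in the branch sets of the position before $\mu$, so they are at distance greater than $g$ from $W$.

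Suppose the tracing of $x$ never stops. Call $e$ *good* if the rank $a$ of $\mu_{e+1}$ is at most the rank of $\mu_e$. Ranks are less than $t$, so at least $k$ of the indices $1,\dots,tk$ are good.

For good $e$, the set $R_e$ is a branch set of index greater than $a$, in a position whose sets $A_1,\dots,A_a$ have not changed since $\mu_{e+1}$. Their union contains $R_{e'}$ for every $e'>e$. Hence the sets $R_e$ with $e$ good are at pairwise distance greater than $2g$, and $x$ is fenced.

We have split $Z(\mu)$ into boundedly many classes, of three kinds.

1. *Vertices assigned to a path $P$ of an extension $\mu'$.* The path $P$ is shortest in $H[D(\mu')]$, and each vertex $x$ of the class is within $\delta_{D(\mu')}$-distance $\rho$ of a vertex of $P$, at position $\pi(x)$ say. Given $s'$, colour $x$ by the parity of $\lfloor\pi(x)/(s'+2\rho+1)\rfloor$. Monochromatic $(\delta_{D(\mu')},s')$-sequences then have bounded $\delta_{D(\mu')}$-diameter.
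2. *Vertices assigned to a common vertex.* By (5), this class has $\delta_E$-diameter at most $2\rho$.
3. *Fenced vertices.* By (5) and Lemma 4.3, applied to $\delta_E/(3\rho)$, they are thin in $(W,\delta_E)$.

Combine the classes by Lemma 4.1. Take those of the first kind first, from the latest move to the earliest, and then the others. The metrics do not increase along this order, because the robber spaces are nested and all lie in $E$. ∎

*Proof of Theorem 2.6.* We define bounded numbers $0=\beta_t\le\beta_{t-1}\le\dots\le\beta_1$ by downward recursion. For every move $\mu$ of rank $i$, colour $Z(\mu)$ by Lemma 5.1 with $s=\beta_{i+1}+2$. Let $\beta_i$ be the resulting diameter bound plus $2s$.

In addition, tag the vertices of $Z(\mu)\cap\Pi(\mu)$ *inner* and the other vertices of $Z(\mu)$ *outer*. The tag is part of the colour, so we use $2c=2^{4-p}$ colours.

Vertices coloured on different branches of the strategy tree are not adjacent. Inner vertices coloured by different moves are not adjacent either, since all ground neighbours of $\Pi(\mu)$ in $D(\mu)$ are coloured by $\mu$ or earlier. So every monochromatic connected set of inner vertices has diameter at most $\beta_1$ in $H[\Omega]$.

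*Claim.* In every position, each outer vertex of $D\cup\partial D$ that is already coloured was coloured by a current move.

Only a merge, of rank $i$ say, could destroy this property. Let $x$ be an outer vertex coloured by the move that built $\Pi_l$, where $l\ge i$. Suppose that $x$ is equal or adjacent to a vertex $x'$ of the next robber space.

By Lemma 3.2, a path in $\Omega$ of length at most $K_l/2$ joins $x$ to $\Pi_l$. Since $x'\in D$, this path contains a vertex $y\in\partial D$. By (S3), $y\in\Pi_a$ for some $a$.

If $a<i$, then $x$ was already coloured when $\Pi_a$ was built, a contradiction. If $a\ge i$, then $y$ is within distance $K_i/10$ of the merged set $A_i$. For $a=i$ this holds because a neighbour of $y$ starts an $i$-candidate. So
$$d(x',A_i)\le1+K_i/2+K_i/10\le K_i,$$
and $x'$ lies in the new barrier, again a contradiction. This proves the claim.

Write $\mu\preceq\mu'$ if $\mu$ is current just after $\mu'$. This is a forest order, and ranks strictly increase along it. By the claim, adjacent outer vertices are coloured by comparable moves. Hence, for a monochromatic connected set $C$ of outer vertices, the moves colouring $C$ have a least element $\mu$, of rank $i$ say.

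We show by downward induction on $i$ that $C$ has $\delta_{E(\mu)}$-diameter at most $\beta_i$. Each component of $C\setminus Z(\mu)$ has a least move $\mu'$ of greater rank, and $E(\mu')\subseteq D(\mu)$. So this component has $\delta_{D(\mu)}$-diameter at most $\beta_{i+1}$. Since $C\subseteq W(\mu)$, the vertices of $Z(\mu)$ on any path in $C$ form a $(\delta_{D(\mu)},\beta_{i+1}+2)$-sequence. The choice of $\beta_i$ completes the induction.

Finally, consider a path in $H[\Omega]$ between ground vertices. Map each of its vertices to a ground vertex nearest in $G$. Every edge becomes a hop, because $2\Lambda+1\le\Delta_p$. So we may take $h_p:=\beta_1$. ∎

## 6 Applications to Excluded Minors

### 6.1 Fat Minors

*Proof of Theorem 1.1.* First let $G$ be as in Proviso 2.2. Any finite set $Y\subseteq V(G)$ is the ground of an arena with singleton cells and no pages, and then $H=G$. Theorem 2.6 gives a $16$-colouring of $Y$ whose monochromatic connected sets have diameter at most $\beta:=\Delta_0h_0$ in $G$. By compactness, $V(G)$ has such a colouring too.

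Now let $G_0$ be locally finite with no $K$-fat $F$ minor, and put $t:=\max\{5,|V(F)|\}$. For $s\ge K$, let $G$ be the graph on $V(G_0)$ joining vertices at distance at most $s$.

Suppose $G$ has a $3$-fat model of $K_t$. Replace each set of the model by its $\lfloor s/2\rfloor$-neighbourhood in $G_0$. The new sets are connected in $G_0$, and the required distances exceed $s$. This yields a $K$-fat model of $F$, a contradiction.

So the first paragraph applies to $G$. In the resulting colouring, every monochromatic sequence with consecutive $G_0$-distances at most $s$ has $G_0$-diameter at most $\beta s$. For $s<K$ we use the colouring for $K$. Thus $f(s)=\beta Ks$ works for all $s$. ∎

A graph $F$ is an *asymptotic minor* of $G$ if it is a $K$-fat minor of $G$ for every $K$.

**Corollary 6.1.** *A locally finite graph of Assouad–Nagata dimension greater than $15$ contains every finite graph as an asymptotic minor.*

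Georgakopoulos and Papasoglu [11] propose the bound $n-1$ on the Assouad–Nagata dimension when $K_{n+1}$ is not an asymptotic minor. Corollary 6.1 confirms this for locally finite graphs and all $n\ge16$.

### 6.2 Induced Minors

A graph is an *induced minor* of $G$ if it arises from an induced subgraph of $G$ by contracting edges.

**Corollary 6.2.** *For every finite graph $F$, the locally finite graphs without $F$ as an induced minor have Assouad–Nagata dimension at most $15$.*

*Proof.* Suppose there is a $3$-fat model of $F$. For each edge $ab$, enlarge $A_a$ by a path in $L_{ab}$ that starts in $A_a$ and ends at its first vertex with a neighbour in $A_b$. The enlarged sets are connected and disjoint, and two of them are adjacent exactly when the corresponding vertices of $F$ are. So $F$ is an induced minor. The statement now follows from Theorem 1.1. ∎

## 7 Conclusion

We turned the exclusion of a fat minor into a monotone strategy for the captain, and coloured the graph along its strategy tree. The excluded graph affects the radii of the barriers and the diameters of the monochromatic sets, but not the number of colours.

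We have not determined the optimal constant. Planar grids show that it is at least $2$, and whether $2$ suffices, as it does for ordinary minors [9], remains open. Our proof loses a factor of two in each of three games, through the inner and outer tags. Can the two tags share their colours?

Local finiteness keeps the playing region and the walls finite. Can the argument be adapted to graphs with vertices of infinite degree?

## A Appendix

Both lemmas on walls use the following construction. Consider a wall of gap $g\ge20$ and a band $B_j$ other than the last. The *zone* of $u$ is the connected set $N_4(T_u[j-1,j+1])$. By (W2), every vertex of $B_j$ outside this zone is apart from $T_u$.

Let $U'$ be a set of indices whose columns are at pairwise distance greater than $g$. Define a graph $\Gamma_j$ on $U'$ by joining $u$ and $v$ if some path in $B_j$ joins their zones and meets no other zone of $U'$. This graph is connected, since $B_j$ is connected and meets all zones.

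The *bridge* of an edge $uv$ of $\Gamma_j$ is the union of such a path and the two zones. It is connected, meets $T_u^j$ and $T_v^j$, lies in $N_4(B[j-1,j+1])$, and is apart from all other columns of $U'$.

### Proof of Lemma 2.7

Suppose $U'$ indexes $N$ cells at pairwise distance greater than $20$. By (A1)–(A3), the cell and columns of one index are at distance greater than $20$ from those of any other index in $U'$.

For each page and each $\ell\le|E(F_0)|$, choose a rooted spanning tree of $\Gamma_{5\ell}$. Fix a linear order on $U'$. Among $r^2$ vertices of a rooted tree there is a chain or an antichain of size $r$. Every sequence of $r^2$ distinct terms has a monotone subsequence of length $r$, by the Erdős–Szekeres theorem.

Apply these facts to the trees one after another. If $N$ is large enough, we obtain $|V(F_0)|$ indices that form, in each tree, an antichain or a chain that is monotone in the fixed order. Identify them with $V(F_0)$, respecting the order of Fact 2.1. In each tree, the path between $a<b$ then avoids all vertices of $F_0$ outside $[a,b]$.

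Assign the three edge classes of $F_0$ to the three pages. Number the edges by nondecreasing length in the order. If edge number $\ell$ is $ab$, let its link be the union of the bridges along the tree path from $a$ to $b$ in the graph $\Gamma_{5\ell}$ of its page.

The branch set of a vertex $x$ consists of $X_x$ and, in each page, $T_x[0,5\ell]$. Here $\ell$ is the largest number of an edge at $x$ in that page, or $0$ if there is none.

Branch sets are pairwise apart. Links are pairwise apart, and apart from the cells and the other pages, by (W2) and (A1). Consider the link of edge $ab$, with number $\ell$, and a vertex $x\ne a,b$.

If $x\notin[a,b]$, the link is apart from the whole column of $x$. If $a<x<b$, every edge at $x$ in the same page is nested inside $ab$, and so has number less than $\ell$. In that case (W2) applies.

We have found a $5$-fat model of $F_0$ in $G$, and hence one of $K_t$. This is a contradiction. ∎

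### Proof of Lemma 2.4

Put $w:=t^3$. A *storey* is an interval $I=[i-5,i+m_0+4]$. A *star* in $I$ consists of a connected *centre* $Q\subseteq N_{g/3}(B[I])$ and $w$ indices, its *leaves*. The leaves must be at pairwise $\delta$-distance greater than $2$, and $d(Q,T_u)=5$ for each leaf $u$.

Choose $m$ so that $[2,m-1]$ contains $\binom t2$ storeys with at least $10\cdot2^w$ bands between any two.

*Claim.* One of these storeys has no star.

Suppose each has a star. Greedily choose $t$ leaves from each, so that all chosen indices are at pairwise $\delta$-distance greater than $1$. This is possible because each earlier choice excludes at most one leaf of a given star. The set $U'$ of chosen indices has size at most $w$, and its columns are at pairwise distance greater than $g$.

Place $t$ tokens on the chosen leaves of the first star, and move them through the wall in order of increasing band index. Between two storeys, use every fifth band $B_j$, staying at least five bands away from both storeys. At such a band, one token may slide along an edge of $\Gamma_j$ to an unoccupied index.

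On a connected graph, such slides transform any $t$-set into any other. So the family of reachable $t$-sets grows strictly at each band used, until it contains all $t$-sets. After at most $2^w$ such bands, the tokens can therefore occupy the chosen leaves of the next star.

The branch set of a token is the union of the column pieces and bridges it traverses. These sets are pairwise apart. Indeed, a bridge is apart from the other columns occupied at its band, and a vacated column is not entered until at least five bands later.

Assign one storey to each pair of tokens. Link the pair by the centre of that storey's star, together with paths of length $5$ to their two columns. This link is apart from the other branch sets by the definition of a star and (W2), and from the other links by (W2). We obtain a $5$-fat model of $K_t$. This contradiction proves the claim.

Fix a storey $I=[i-5,i+m_0+4]$ without a star. Choose a maximal set of indices, the *markers*, whose sets $T_u[i-2,i+2]$ are at pairwise distance greater than $10$. Their zones at $B_i$ are disjoint, and each is apart from the columns of the other markers.

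Let $J$ be the connected graph induced by $B_i$ and these zones, with each zone contracted to its marker. We identify vertex sets of $J$ with the sets they represent. A set of $J$ that avoids a marker $u$, but contains a neighbour of it, is at distance exactly $5$ from $T_u$.

For $S\subseteq V(J)$, let $\nu(S)$ be the largest number of markers in $S$ at pairwise $\delta$-distance greater than $5$. Choose a maximal family of disjoint connected sets with $\nu=2w$, called *kernels*. Every component of the remainder has $\nu<2w$. Add each such component to an adjacent kernel, and call the resulting sets *regions*. If there is no kernel, $J$ is the only region.

Every region has $\nu\le2w(w+1)$. Otherwise, $w$ different components added to its kernel contain markers at pairwise $\delta$-distance greater than $5$. The kernel, together with paths in these components ending just before the markers, is then the centre of a star.

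For each index $u$, choose a marker $\bar u$ with $d(T_u[i-2,i+2],T_{\bar u}[i-2,i+2])\le10$. Then $\delta(u,\bar u)\le1$. For a region $X$ put
$$\Theta(X):=X\cup\bigcup_{u:\ \bar u\in X}N_{10}(T_u[i-2,i+2]),\qquad \Theta^+(X):=\Theta(X)\cup\bigcup_{u:\ \bar u\in X}T_u[I].$$
Both sets are connected. Two distinct regions *conflict* if their sets $\Theta^+$ are within distance $g/10$.

Two conflicting regions are joined by a connected set, a *connector*, lying in $N_{g/3}(B[I])$. It consists of a path of length at most $g/10$ and, if needed at an end, the sets $N_{10}(T_u[I])$ and $N_{10}(T_{\bar u}[I])$ for one index $u$ at that end.

The at most four indices used have $\delta$-diameter at most $3$. Any index whose column is not apart from the connector is within $\delta$-distance $1$ of one of them. If no index is used, all indices whose columns are not apart from the connector are within $\delta$-distance $1$ of each other. In both cases these indices form a set of $\delta$-diameter at most $5$.

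Suppose a region $X_0$ conflicts with $w$ regions $X_1,\dots,X_w$, and fix the $w$ connectors. Each $X_a$ contains $2w$ markers at pairwise $\delta$-distance greater than $5$. For $a=1,\dots,w$, choose one of them, $u_a$, whose column is apart from all connectors and whose $\delta$-distance from the earlier choices exceeds $2$. This is possible because each connector and each earlier choice excludes at most one of the $2w$ markers.

Take $X_0$, the connectors, and in each $X_a$ a path from its connector that ends just before $u_a$. Their union is the centre of a star, a contradiction.

So every region conflicts with fewer than $w$ others. Colour the regions with $w$ colours so that conflicting regions differ. Cover the markers of each region by at most $2w(w+1)$ numbered $\delta$-balls of radius $5$.

For an index $u$, let $X$ be the region of $\bar u$ and put $\Theta_u:=\Theta(X)$. Let the class of $u$ be the pair consisting of the colour of $X$ and the number of a ball containing $\bar u$. There are at most $\kappa:=2w^2(w+1)$ classes.

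If $u,v$ are in the same class and satisfy the premise of (1), then their regions coincide and their markers lie in one ball. Hence $\Theta_u=\Theta_v$ and $\delta(u,v)\le12$. ∎

### Proof of Lemma 4.2

At least $n/2$ of the sets have at most $3q'$ elements. Put $\lambda_e:=2g\,(100q'(m+1))^e$. The *offsets* of a set $S$ are the numbers $h-\min S$ for $h\in S$.

A set with at most $3q'$ elements has offsets in at most half of the ranges $(\lambda_e,\lambda_{e+1}]$ with $0\le e<6q'$. So, for some $e$, at least $n/4$ of the sets have no offset in $(\lambda_e,\lambda_{e+1}]$.

If $n\ge\lambda_{6q'}$, then $\{0,\dots,q'n\}$ is covered by at most $3q'n/\lambda_{e+1}$ intervals of $\lambda_{e+1}$ integers each. One of these intervals contains the minima of at least
$$\lambda_{e+1}/(12q')\ \ge\ 8(m+1)\lambda_e$$
of those sets. Order these minima and take every $(2\lambda_e)$-th one until $m+1$ are chosen.

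Then $f_{j+1}-f_j>\lambda_e\ge2g$ and $f_{m+1}-f_j<\lambda_{e+1}$. Hence $S_j$ avoids $[f_{j+1},f_{m+1}]$. ∎
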